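\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=3cm,right=3cm,top=3.3cm,bottom=3.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Cov}{Cov}
\allowdisplaybreaks

\begin{document}

\title[Energy conserving weak solutions to the $p$-wave equation]{On existence and non-uniqueness of energy conserving weak solutions to the $p$-wave equation}
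\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for $\partial_t^2u=\dv(|\nabla u|^{p-2}\nabla u)$, $1<p<\infty$, $p\neq2$, on a bounded open set of any dimension. Using dissipative solutions which carry their energy as a separate variable, we prove that (i) every datum of finite energy has a global weak solution whose energy never exceeds its initial value and equals it at almost every time; (ii) every larger continuous energy profile is attained as well; (iii) the solutions in (i) are not unique for a dense set of data. Statements (ii) and (iii) hold for all strictly convex $C^1$ stored energies of $p$-growth. This answers an existence question going back to J.-L.~Lions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Compactness methods say little about the global solvability of quasilinear hyperbolic equations in several space variables. For fluid equations, the picture was changed by the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS09,DS10}. Wiedemann \cite{Wi11} used it to solve the incompressible Euler equations for every $L^2$ datum, at the price of an initial jump of the energy. Sz\'ekelyhidi and Wiedemann \cite{SW12} obtained the energy inequality for a dense set of data, and Chen, Vasseur and Yu \cite{CVY21} did the same for isentropic gases. Very recently, Demmel and Wiedemann \cite{DW26} reached the energy inequality for all data of the incompressible system.

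Much less is known for quasilinear wave equations. The model problem is
\begin{equation}\label{eq:p}
\partial_t^2u=\dv\big(|\nabla u|^{p-2}\nabla u\big).
\end{equation}
The question whether equations of this type have global weak solutions goes back to J.-L.~Lions \cite{Li69}, see also the discussion by Serra and Tilli \cite{ST16}. To our knowledge it has remained open in dimension $d\geq2$ for $p\neq2$, even for smooth data and with no condition on the energy. In one dimension, compensated compactness gives entropy solutions for a class of stress--strain laws, as shown by DiPerna \cite{Di83} and Shearer \cite{Sh94}. In higher dimensions, weak solutions exist once a viscous term is added, see Tsutsumi \cite{Ts71} and Friesecke and Dolzmann \cite{FD97}. Without viscosity one has Young measure solutions, see Demoulini \cite{De97} and Rieger \cite{Ri03}. Convex integration was applied by Kim and Koh \cite{KK19} to one dimensional equations with a non-monotone stress.

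\medskip

Here we consider, on a bounded open set $\Omega\subset\R^d$, $d\geq1$, the problem
\begin{equation}\label{eq:w}
\partial_t^2u=\dv S(\nabla u),\qquad u|_{\partial\Omega}=0,\qquad (u,\partial_tu)(0)=(u_0,v_0).
\end{equation}
The unknown $u$ is scalar, and $S=\nabla W$ for a strictly convex stored energy $W$ of $p$-growth, $p\neq2$. The energy of a solution is
\[
E(t)=\int_\Omega\Big(\frac12|\partial_tu(t)|^2+W(\nabla u(t))\Big)\dif x,
\]
and $E_0$ denotes the energy of the datum.

Our definition of dissipative solutions follows the form of that of Hofmanov\'a, Zhu and Zhu \cite{HZZ22}, developed for the stochastic Euler equations. They make a continuous energy variable $z$ part of a dissipative solution and tie it to the stress defect by an inequality. They then use convex integration to produce weak solutions with a prescribed energy, and they concatenate solutions in time. For \eqref{eq:w} we take $z$ to be a prescribed bound on the energy, and we obtain the following results.

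\begin{enumerate}
\item[(i)] \textbf{Existence of energy conserving solutions:} For every $p\in(1,\infty)\setminus\{2\}$ and every datum in $W^{1,p}_0\times L^2$, equation \eqref{eq:p} has a global weak solution with $E(t)\leq E_0$ for all $t$ and $E(t)=E_0$ for a.e.\ $t$. The same holds for the uniformly hyperbolic equation $\partial_t^2u=\dv((1+|\nabla u|^2)\nabla u)$. See Theorem~\ref{th:main}.
\item[(ii)] \textbf{Existence with a prescribed energy:} For general $W$, every datum and every continuous $z$ with $z(t)>E_0$ for $t>0$, there are infinitely many global weak solutions with $E=z$ a.e. This includes the orthotropic operator $\sum_i\partial_i(|\partial_iu|^{p-2}\partial_iu)$. See Theorem~\ref{th:z}.
\item[(iii)] \textbf{Non-uniqueness:} For general $W$, the data with infinitely many solutions as in (i) are dense in the energy space. See Theorem~\ref{th:non}.
\end{enumerate}

The main difficulty lies in (i). The argument of \cite{DW26} gains spare energy by taking convex combinations of subsolutions. This is not available here. Oscillations of $\nabla u$ force oscillations of $\partial_tu$, and the relaxed energy which accounts for this cost is not convex.

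Instead we distinguish two kinds of times. Near a typical time at which the relaxed energy is smaller than $z$, we cut out a short interval and insert an exact solution with the same end states. For this we use a mollifier whose width shrinks at the end points, as is done at the initial time in \cite{DW26}. We also use the Baire category method in the form of \cite{DM97,Ki03,DS09}.

At the remaining times there is no room for convex integration, and we show that none is needed. Any oscillation present at such a time must produce its stress at the least possible cost. For \eqref{eq:p}, this forces $\nabla u$ to oscillate between just two values, and a jump between them carries a nonzero driving force in the sense of \cite{AK90}. Our approximations satisfy one additional conservation law, which rules out such oscillations. For $p<2$ this is the balance of energy. For $p>2$ the energy flux is not integrable, and we use the balance of pseudo-momentum. The two laws were used together in one dimension by DiPerna \cite{Di85}. With only one of them, the div--curl lemma merely yields a gap in the possible volume fractions. Lemma~\ref{lem:two} completes the argument by blowing up cubes with an intermediate volume fraction, a device familiar from the study of incompatible wells \cite{BJ15}.

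Let us also say what is not proved. We control the total energy only. The bound $E\leq E_0$ is the one on which weak--strong uniqueness rests \cite{DST12}, but we do not claim the local entropy inequality. Moreover, (i) uses the structural condition (W2) below, and we do not know whether it holds for the orthotropic operator.

\section{Notations}

\subsection{Function spaces}\label{s:fs}

We fix $p\in(1,\infty)\setminus\{2\}$ and put $p'=p/(p-1)$. Function spaces are taken over $\Omega$ unless stated otherwise, and $C_w$ stands for weak continuity in time. We always write
\[
v=\partial_tu,\qquad F=\nabla u,\qquad \X=L^2(\Omega)\times L^p(\Omega;\R^d)\times L^{p'}(\Omega;\R^d).
\]
The Hardy--Littlewood maximal function over centered cubes is denoted by $\cM$.

A sequence $F_k$ bounded in $L^p$ has a subsequence generating a Young measure $\nu$. If $\phi\geq0$ is continuous, then every weak-star limit of $\phi(F_k)$ in the sense of measures dominates $\la\nu,\phi\ra$. Equality holds if and only if $\phi(F_k)$ is locally equi-integrable. See \cite{Mu99} for these facts.

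For sequences of distributions on an open subset of $\R^n$, we write $g_k\approx h_k$ if $g_k-h_k$ is the divergence, in all $n$ variables, of a vector field tending to zero in $L^1_\loc$.

\subsection{Stored energy}

The following assumption is in force throughout.

\smallskip
(W1) $W\in C^1(\R^d)$ is strictly convex, $W\geq W(0)=0$, and $C^{-1}|A|^p-C\leq W(A)\leq C(1+|A|^p)$.
\smallskip

It implies that $S=\nabla W$ is strictly monotone, that $|S(A)|\leq C(1+|A|^{p-1})$ and that $A\cdot S(A)\geq W(A)$. By Section~\ref{s:fs} and the strict Jensen inequality,
\begin{equation}\label{eq:strong}
\text{weak convergence in $W_0^{1,p}\times L^2$ and convergence of the energy imply strong convergence.}
\end{equation}

For $\alpha,\beta\in\R^d$ we define
\[
G(A)=W(A)+\tfrac12A\cdot S(A),\qquad M(\alpha,\beta)=\max_{A\in\R^d}\big(\alpha\cdot A+\beta\cdot S(A)-G(A)\big)\geq0 .
\]
Let $K(\alpha,\beta)$ be the compact set of maximizers. The driving force between two strains is
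\[
f(A_0,A_1)=W(A_1)-W(A_0)-\tfrac12\big(S(A_0)+S(A_1)\big)\cdot(A_1-A_0)=-f(A_1,A_0).
\]
For the result (i) we need one more assumption.

\smallskip
(W2) Every $K(\alpha,\beta)$ has at most two points, and if it has two points $A_0,A_1$, then $f(A_0,A_1)\neq0$.

\begin{lemma}\label{lem:ex}
The functions $W(A)=\frac1p|A|^p$ and $W(A)=\frac12|A|^2+\frac14|A|^4$ satisfy \emph{(W2)}.
\end{lemma}

\begin{proof}
Write $W=\phi(r)$ and $G=g(r)$ with $r=|A|$, and let $M=M(\alpha,\beta)$. On the sphere of radius $r>0$ we have $\alpha\cdot A+\beta\cdot S(A)=(r\alpha+\phi'(r)\beta)\cdot A/r$. Hence
\[
P(r)=(g(r)+M)^2-|r\alpha+\phi'(r)\beta|^2\geq0,
\]
and $K(\alpha,\beta)$ meets the sphere of radius $r\geq0$ exactly when $P(r)=0$. It then meets it in a single point, since $g(r)+M>0$ for $r>0$. Positive zeros of $P$ are at least double.

In the second example, $P$ is a polynomial of degree four in $r^2$, so it has at most two zeros in $[0,\infty)$. In the first, $P$ is a nontrivial combination of $r^{2p},r^{2p-2},r^p,r^2,1$. By Descartes' rule it has at most four positive zeros counted with multiplicity, and at most three if $P(0)=0$. Again there are at most two zeros in $[0,\infty)$.

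It remains to show that $f(A_0,A_1)\neq0$ whenever $r_0=|A_0|<r_1=|A_1|$. The quadratic term does not contribute to $f$, so it suffices to treat $\frac1p|A|^p$, for which
\[
2f(A_0,A_1)=(p-2)\int_{r_0}^{r_1}(A_0\cdot A_1-r^2)\,r^{p-3}\dif r .
\]
The integral is negative if $r_0=0$. Otherwise we use $A_0\cdot A_1\leq r_0r_1$ and substitute $r=\sqrt{r_0r_1}\exp(s)$. With $L=\frac12\log(r_1/r_0)$, this bounds the integral from above by
\[
(r_0r_1)^{p/2}\int_{-L}^L\big(\cosh((p-2)s)-\cosh(ps)\big)\dif s ,
\]
which is negative because $|p-2|<p$.
\end{proof}

\section{Class of dissipative solutions}

\subsection{Preliminary discussion}

We rewrite \eqref{eq:w} as the linear system
\begin{equation}\label{eq:lin}
\partial_tu=v,\qquad\partial_tv=\dv\Sigma,
\end{equation}
together with the constraint $\Sigma=S(F)$. Suppose that the gradients of approximate solutions generate a Young measure $\nu$. The limit then solves \eqref{eq:lin} with
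\begin{equation}\label{eq:mom}
F=\la\nu,A\ra,\qquad\Sigma=\la\nu,S(A)\ra .
\end{equation}
Equipartition of energy suggests that the variance of the velocity is
\[
\Cov(\nu):=\la\nu,A\cdot S(A)\ra-F\cdot\Sigma=\frac12\iint(A-B)\cdot(S(A)-S(B))\dif\nu(A)\dif\nu(B)\geq0 .
\]
The limiting energy density is therefore
\begin{equation}\label{eq:en}
\tfrac12v^2+\tfrac12\Cov(\nu)+\la\nu,W\ra=\tfrac12v^2-\tfrac12F\cdot\Sigma+\la\nu,G\ra .
\end{equation}
The relaxed energy is the least value of \eqref{eq:en} compatible with \eqref{eq:mom}. A dissipative solution is a solution of \eqref{eq:lin} whose relaxed energy is dominated by an energy variable $z$.

\subsection{Relaxed energy}

For $U=(v,F,\Sigma)\in\R^{1+2d}$ we set
\[
\Phi(F,\Sigma)=\sup_{\alpha,\beta}\big(\alpha\cdot F+\beta\cdot\Sigma-M(\alpha,\beta)\big),\qquad
e(U)=\tfrac12v^2-\tfrac12F\cdot\Sigma+\Phi(F,\Sigma).
\]
For $U\in\X$ we write $\cE(U)=\int_\Omega e(U)\dif x$. A vector $\hat U=(\hat v,\hat F,\hat\Sigma)$ is called a \emph{wave} if $\hat v^2=\hat F\cdot\hat\Sigma>0$.

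\begin{lemma}\label{lem:e}
The relaxed energy has the following properties.
\begin{enumerate}
\item[i)] If a probability measure $\nu$ with finite $p$-th moment satisfies \eqref{eq:mom}, then $\la\nu,G\ra\geq\Phi(F,\Sigma)$. In case of equality, $\nu$ is supported in some $K(\alpha,\beta)$.
\item[ii)] $e\geq0$ and $e(v,F,S(F))=\frac12v^2+W(F)$.
\item[iii)] $\cE$ has bounded sublevel sets and is Lipschitz on bounded subsets of $\X$.
\item[iv)] For every $R\geq1$ there is $\delta_R\in(0,1)$ with the following property. If $U$ lies in the open set
\[
\mathcal O_R=\{|U|<R,\ |\Sigma-S(F)|>1/R\},
\]
then there is a wave $\hat U$ with $|\hat U|=\delta_R$ such that $s\mapsto e(U+s\hat U)$ is affine on $[-1,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Growth.} Let $\varrho^p=|\alpha|^{p'}+|\beta|^p$, $X=|\alpha|/\varrho^{p-1}$ and $Y=|\beta|/\varrho$, so that $X^{p'}+Y^p=1$. Test the definition of $M$ with the vectors of length $s\varrho$ in the directions of $\alpha$ and of $\beta$. For $s\varrho$ large we get
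\[
\varrho^{-p}M(\alpha,\beta)\geq\max\big(Xs-CYs^{p-1},\ C^{-1}Ys^{p-1}-Xs\big)-Cs^p .
\]
For each $(X,Y)$ the right hand side is positive for small $s>0$. Indeed, if $p>2$ we use the first entry when $X>0$ and the second when $X=0$. If $p<2$ we use the second entry when $Y>0$ and the first when $Y=0$. By compactness, finitely many values of $s$ give a uniform positive lower bound. Hence $M\geq C^{-1}\varrho^p-C$ and
\begin{equation}\label{eq:gr}
0\leq\Phi(F,\Sigma)\leq C(1+|F|^p+|\Sigma|^{p'}).
\end{equation}

\emph{Step 2: Representation.} Since $\Phi$ is convex and finite, we can pick $(\alpha,\beta)\in\partial\Phi(F,\Sigma)$. Integrating the inequality $G(A)\geq\alpha\cdot A+\beta\cdot S(A)-M(\alpha,\beta)$ against $\nu$ gives i).

Moreover $(F,\Sigma)\in\partial M(\alpha,\beta)$. Locally, $M$ is a maximum of a compact family of affine functions, so $\partial M(\alpha,\beta)$ is the convex hull of $\{(A,S(A)):A\in K(\alpha,\beta)\}$. On this hull $\Phi$ is affine. By Carath\'eodory's theorem, equality in i) is thus attained by a measure $\nu=\sum_i\lambda_i\delta_{A_i}$ with at most $2d+1$ atoms $A_i\in K(\alpha,\beta)$.

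For this $\nu$, \eqref{eq:en} gives $e(U)\geq\frac12v^2+\la\nu,W\ra$. By Jensen's inequality,
\[
\la\nu,W\ra\geq W(F),\qquad \la\nu,W\ra\geq C^{-1}(|F|^p+|\Sigma|^{p'})-C.
\]
Together with $\Phi(F,S(F))\leq G(F)$, this proves ii) and the first part of iii). The functional $\int_\Omega\Phi$ is convex and, by \eqref{eq:gr}, bounded on bounded sets. It is therefore Lipschitz on bounded sets, which completes iii).

\emph{Step 3: Waves.} Let $\lambda_1$ be the largest weight. For $i\geq2$ define the waves
\[
\hat U_i=\lambda_i\big(c_i,\,A_i-A_1,\,S(A_i)-S(A_1)\big),\qquad c_i^2=(A_i-A_1)\cdot(S(A_i)-S(A_1)).
\]
For $|s|\leq1$, the last two components of $U+s\hat U_i$ stay in the hull from Step 2. The quadratic form $v^2-F\cdot\Sigma$ is affine along every wave. So $e$ is affine on this segment.

Finally, $|F-A_1|+|\Sigma-S(A_1)|\leq4d\max_i|\hat U_i|$, and $S$ is uniformly continuous on bounded sets. Hence $\max_i|\hat U_i|$ is bounded away from zero on $\mathcal O_R$. Shortening the longest $\hat U_i$ gives iv).
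\end{proof}

\subsection{Dissipative and weak solutions}

Let $I$ be a closed interval.

\begin{definition}\label{def:d}
A triple $(u,\Sigma,z)$ is a dissipative solution on $I$ provided

\emph{(D1)} $u\in C_w(I;W_0^{1,p})$, $v\in C_w(I;L^2)$, $\Sigma\in L^\infty_\loc(I;L^{p'})$ and $z\in C(I)$;

\emph{(D2)} the system \eqref{eq:lin} holds in the sense of distributions;

\emph{(D3)} the state $U=(v,\nabla u,\Sigma)$ satisfies $\cE(U(t))\leq z(t)$ for a.e.\ $t\in I$.

It is called strict if $I$ is compact, $U\in C(I;\X)$ and $\cE(U(t))<z(t)$ for all $t\in I$.
\end{definition}

\begin{definition}
A function $u$ is a weak solution on $I$ provided $u\in C_w(I;W_0^{1,p})$, $\partial_tu\in C_w(I;L^2)$ and $\partial_t^2u=\dv S(\nabla u)$ in the sense of distributions. It is global if $I=[0,\infty)$.
\end{definition}

Every solution of \eqref{eq:lin} with $u\in L^\infty_\loc(I;W_0^{1,p})$ and $U\in L^\infty_\loc(I;\X)$ has a representative for which $(u,v)$ is weakly continuous. We always use this one. Then $E$ is lower semicontinuous in time, so that
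\begin{equation}\label{eq:all}
E(t)\leq z(t)\ \text{ for a.e.\ }t\quad\Longrightarrow\quad E(t)\leq z(t)\ \text{ for all }t .
\end{equation}

\section{Existence and rigidity of dissipative solutions}

The aim of this section is the following result.

\begin{theorem}\label{th:d}
Suppose that \emph{(W1)} holds. For every $(u_0,v_0)\in W_0^{1,p}\times L^2$ there is a dissipative solution on $[0,\infty)$ with this datum and with $z\equiv E_0$. If \emph{(W2)} holds as well, then this solution satisfies
\begin{equation}\label{eq:rig}
\Sigma(t)=S(\nabla u(t))\quad\text{for a.e.\ $t$ such that }\cE(U(t))=z(t).
\end{equation}
\end{theorem}

\subsection{Approximation}

Fix an integer $m>d/2+1$. For $\eps>0$ we consider
\begin{align}
\partial_tv&=\dv S(F)-\eps^{2m-2}(-\Delta)^mu,\qquad u(t)\in H^m_0,&&\text{if }p>2,\label{eq:a1}\\
\partial_tv&=\dv(S(F)+Z),\quad Z=\eps F+\eps^2\nabla v,\qquad u(t)\in H^1_0,&&\text{if }p<2.\label{eq:a2}
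\end{align}
The additional energy $\kappa$ and the dissipation $\omega$ are
\[
(\kappa,\omega)=(\eps^{2m-2}|\nabla^mu|^2,\,0)\ \text{ if }p>2,\qquad(\kappa,\omega)=(\eps|F|^2,\,\eps^2|\nabla v|^2)\ \text{ if }p<2 .
\]

\begin{lemma}\label{lem:app}
For data in $C_c^\infty(\Omega)\times L^2$, these problems have global weak solutions with
\begin{equation}\label{eq:ea}
E(t)+\frac12\int_\Omega\kappa(t)\dif x+\int_0^t\!\!\int_\Omega\omega\dif x\dif s\leq E(0)+\frac12\int_\Omega\kappa(0)\dif x .
\end{equation}
If $p>2$, then for every $\xi\in\R^d$
\begin{equation}\label{eq:c1}
\partial_t(v\,\xi\cdot F)-\dv\Big((\xi\cdot F)S(F)+\big(\tfrac12v^2-W(F)\big)\xi\Big)=\sum_{1\leq|\iota|\leq m}\eps^{|\iota|-1}\partial_x^\iota C_\iota ,
\end{equation}
where $|C_\iota|\leq C|\xi|\sqrt\kappa\,\big|\eps^{m-|\iota|}\nabla^{m-|\iota|}F\big|$. If $p<2$, then
\begin{equation}\label{eq:c2}
\partial_t\big(\tfrac12v^2+W(F)+\tfrac12\kappa\big)-\dv\big(v\,(S(F)+Z)\big)=-\omega .
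\end{equation}
\end{lemma}

\begin{proof}
We use Galerkin approximations $u_n$, which satisfy \eqref{eq:ea} with equality.

Let $p>2$. The $u_n$ are bounded in $L^\infty(0,T;H_0^m)\cap W^{1,\infty}(0,T;L^2)$, hence precompact in $C([0,T];C^1(\overline\Omega))$. So we can pass to the limit. To obtain \eqref{eq:c1}, mollify \eqref{eq:a1} in space and multiply it by $\zeta\,\xi\cdot\nabla u^*$, where $u^*$ is the mollified solution and $\zeta$ is a test function. Expand $\nabla^mu^*:\nabla^m(\zeta\,\xi\cdot\nabla u^*)$ by the Leibniz rule. The only term with $m+1$ derivatives is $\frac12\zeta\,\xi\cdot\nabla|\nabla^mu^*|^2$, which we integrate by parts. Since $F$ is bounded and $\nabla F\in L^2$, the mollification can then be removed, and $S(F)\cdot(\xi\cdot\nabla)F=\xi\cdot\nabla W(F)$.

Let $p<2$, and take the eigenfunctions of the Dirichlet Laplacian as a basis. The $v_n$ are bounded in $L^2(0,T;H_0^1)\cap H^1(0,T;H^{-1})$, so a subsequence converges strongly in $L^2$. Let $\bar S$ be the weak limit of $S(F_n)$. Testing with $u_n$ gives
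\[
\int_0^T\!\!\int_\Omega(S(F_n)+\eps F_n)\cdot F_n=\int_0^T\|v_n\|_{L^2}^2-\Big[\int_\Omega\Big(u_nv_n+\frac{\eps^2}2|F_n|^2\Big)\Big]_0^T .
\]
The limit satisfies the same identity with $\bar S$. Hence the upper limit of the left hand side is at most $\iint(\bar S+\eps F)\cdot F$. By monotonicity, $F_n\to F$ in $L^2$, and so $\bar S=S(F)$. As $v\in L^2(0,T;H^1_0)$, we may test \eqref{eq:a2} with $\zeta v$, which gives \eqref{eq:c2}.
\end{proof}

\subsection{Existence}\label{s:ex}

Choose $u_k(0)\in C_c^\infty(\Omega)$ converging to $u_0$ in $W_0^{1,p}$. Then choose $\eps_k\to0$ so fast that $\int_\Omega\kappa_k(0)\to0$. Let $u_k$ be the solutions from Lemma~\ref{lem:app} with $v_k(0)=v_0$.

By \eqref{eq:ea} we may assume that $(u_k,v_k)\to(u,v)$ in $C_w([0,T];W_0^{1,p}\times L^2)$ and $u_k\to u$ in $C([0,T];L^p)$ for all $T$, and that $F_k$ generates a Young measure $\nu$. The regularizing terms vanish in the sense of distributions. Thus (D1) and (D2) hold, with $\Sigma$ given by \eqref{eq:mom}.

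We may also assume that $v_k^2$, $W(F_k)$, $\kappa_k$ converge to measures $\overline{v^2}$, $\overline W$, $\overline\kappa$ on $(0,\infty)\times\Omega$, and that $\int_0^t\int_\Omega\omega_k\to\mathfrak d(t)$ for all $t$. We claim that
\begin{equation}\label{eq:vir}
\overline{v^2}\geq v^2+\Cov(\nu).
\end{equation}

Let $\zeta\geq0$ be a test function. Put $\Theta(s)=s$ if $p>2$, and $\Theta(s)=L\arctan(s/L)$ if $p<2$. Testing the equation with $\zeta\Theta(u_k)$ and using $0<\Theta'\leq1$, we get
\[
\iint\zeta v_k^2\geq\iint\zeta\,\Theta'(u_k)\big(F_k\cdot S(F_k)+\kappa_k\big)+\iint\Theta(u_k)\big(S(F_k)\cdot\nabla\zeta-v_k\partial_t\zeta\big)+o(1).
\]
For $p>2$ we have used that $\eps_k^{m-1}\nabla^ju_k\to0$ in $L^2_\loc$ for $j<m$, by interpolation. For $p<2$ we have used that $Z_k\to0$ in $L^2_\loc$ and that $|\eps_k^2\nabla v_k\cdot F_k|\leq\sqrt{\eps_k\omega_k\kappa_k}$.

The last integral converges to $\iint\Theta(u)(\Sigma\cdot\nabla\zeta-v\partial_t\zeta)$. This equals $\iint\zeta\,\Theta'(u)(v^2-F\cdot\Sigma)$, as one sees by testing \eqref{eq:lin} with mollifications of $\zeta\Theta(u)$. Since $A\cdot S(A)\geq0$ and $\Theta'(u_k)\to\Theta'(u)$ in measure, we conclude that $\overline{v^2}\geq\Theta'(u)(v^2+\Cov(\nu))$. Letting $L\to\infty$ proves \eqref{eq:vir}.

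By \eqref{eq:en} we now have $\frac12\overline{v^2}+\overline W+\frac12\overline\kappa=e(U)+\mathfrak D$, where
\begin{equation}\label{eq:D}
\mathfrak D=\tfrac12\big(\overline{v^2}-v^2-\Cov(\nu)\big)+\big(\overline W-\la\nu,W\ra\big)+\tfrac12\overline\kappa+\big(\la\nu,G\ra-\Phi(F,\Sigma)\big).
\end{equation}
All four terms are nonnegative measures. Hence \eqref{eq:ea} yields
\begin{equation}\label{eq:bal}
\big(\cE(U(t))+\mathfrak d(t)\big)\dif t+\mathfrak D(\mathrm dt\times\Omega)\leq E_0\dif t .
\end{equation}
This gives (D3) and proves the first part of Theorem~\ref{th:d}.

\subsection{Two-phase sequences}

The second part rests on the next lemma. We write $Q_r(y)=y+(-r,r)^n$ and $Q=Q_1(0)$, where $n\geq2$.

\begin{lemma}\label{lem:two}
Let $\gamma>0$. Let $a_k,b_k$ be bounded in $L^6(Q)$ and such that $\mu_k=a_k+b_k$ takes values in $\{0,1\}$. Suppose that
\begin{equation}\label{eq:two}
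\partial_ia_k\approx0\ \ (i\neq1),\qquad\partial_ib_k\approx0\ \ (i\neq2),\qquad\partial_1(b_k^2+\gamma\mu_k)+\partial_2(a_k^2+\gamma\mu_k)\approx0 .
\end{equation}
If $\mu_k$ converges weakly to a constant $\theta$, then $\theta\in\{0,1\}$.
\end{lemma}

\begin{proof}
In Steps 1 and 2 we do not assume that the weak limit of $\mu_k$ is constant. Pass to a subsequence generating a Young measure, and denote its averages by $\la\cdot\ra$. Put $\bar a=\la a\ra$ and $a'=a-\bar a$, and likewise for $b$ and $\mu$. Let $\gamma_0=\min(4\gamma,1)$.

\emph{Step 1: A gap.} We apply Lemma~\ref{lem:dc} to the curl-free fields $(a_k,0,\dots,0)$ and $(0,b_k,0,\dots,0)$, and to the divergence-free fields $(b_k,0,\dots,0)$ and $(b_k^2+\gamma\mu_k,a_k^2+\gamma\mu_k,0,\dots,0)$, all understood up to $\approx$. This gives, a.e.\ in $Q$,
\[
\la a'b'\ra=0,\qquad\la a'b'^2\ra+\gamma\la a'\mu'\ra=0,\qquad\la b'a'^2\ra+\gamma\la b'\mu'\ra=0 .
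\]
Adding the last two identities and using the first, we find
\[
\la a'b'(1-\mu)\ra=-\la a'b'\mu'\ra=\gamma\la\mu'^2\ra=\gamma\bar\mu(1-\bar\mu).
\]
Where $\mu=0$ we have $a'+b'=-\bar\mu$, and therefore $a'b'\leq\bar\mu^2/4$. Thus $\gamma\bar\mu(1-\bar\mu)\leq\frac14\bar\mu^2(1-\bar\mu)$, that is,
\begin{equation}\label{eq:gap}
\bar\mu\in\{0\}\cup[\gamma_0,1]\quad\text{a.e.}
\end{equation}

\emph{Step 2: If $\bar\mu$ vanishes on a set of positive measure, then $\bar\mu\equiv0$.} By \eqref{eq:two}, $\bar a$ depends only on $y_1$ and $\bar b$ only on $y_2$. The essential infimum of $\bar\mu$ is zero, so we can write $\bar\mu=g(y_1)+h(y_2)$ with $g,h\geq0$. Both $\{g=0\}$ and $\{h=0\}$ have positive measure. By \eqref{eq:gap}, $g\in\{0\}\cup[\gamma_0,1]$ a.e.

Put $P_1=\la b'^2\ra+\gamma\bar\mu$ and $P_2=\la a'^2\ra+\gamma\bar\mu$. Since $\la a'^2\ra+\la b'^2\ra=\bar\mu(1-\bar\mu)$, we obtain from \eqref{eq:two}
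\[
\partial_1P_1+\partial_2P_2=0,\qquad\gamma\bar\mu\leq P_1,P_2\leq(1+\gamma)\bar\mu .
\]
Choose a smooth, compactly supported probability density $\psi(y_2,\dots,y_n)$ such that $\eta:=(1+\gamma)\int h\psi<\gamma\gamma_0$. The function $J(y_1)=\int P_1\psi$ is Lipschitz, because $J'=\int P_2\partial_2\psi$. It satisfies $J\leq\eta$ a.e.\ on $\{g=0\}$, and $J\geq\gamma\gamma_0$ a.e.\ on $\{g>0\}$. By continuity, $\{g>0\}$ is a null set. The same argument applies to $h$.

\emph{Step 3: Blow-up.} Suppose that $0<\theta<1$, and fix $0<\delta<\min(\theta,\gamma_0)$. Let $\mathfrak e_k$ be the sum of the moduli of the error fields in \eqref{eq:two}, restricted to $Q_{1/2}(0)$. Then $\mathfrak e_k\to0$ in $L^1$.

For large $k$, the measure of $\{\mu_k=0\}\cap Q_{1/4}(0)$ is bounded away from zero. By the weak type inequality for $\cM$, this set contains a Lebesgue point $y_k$ of $\mu_k$ with
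\[
\cM\big(\mathbf 1_Q(a_k^6+b_k^6)\big)(y_k)\leq C,\qquad\cM\mathfrak e_k(y_k)\to0 .
\]
The mean of $\mu_k$ over $Q_r(y_k)$ is continuous in $r$ and tends to zero as $r\to0$. For $r=1/4$ it tends to $\theta$ as $k\to\infty$. Hence, for large $k$, it equals $\delta$ for some $r_k\in(0,1/4)$.

Rescale $Q_{r_k}(y_k)$ to $Q$. The new sequences are bounded in $L^6(Q)$ and satisfy \eqref{eq:two}, and their limit $\bar\mu$ has mean $\delta$. By \eqref{eq:gap}, $\bar\mu$ vanishes on a set of positive measure. By Step 2 it vanishes identically, contradicting $\delta>0$.
\end{proof}

\subsection{Rigidity}

We now prove \eqref{eq:rig} for the solution of Section~\ref{s:ex}.

\begin{proof}[Proof of the second part of Theorem~\ref{th:d}]
Let $\mathcal T=\{t:\cE(U(t))=E_0\}$. It suffices to show that $\nu$ is a Dirac mass a.e.\ on $\mathcal T\times\Omega$.

\emph{Step 1: Localization.} By \eqref{eq:bal}, $\mathfrak D(\mathcal T\times\Omega)=0$ and $\mathfrak d=0$ a.e.\ on $\mathcal T$. So a.e.\ $(t,x)\in\mathcal T\times\Omega$ has the following properties:
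\begin{itemize}
\item $\mathfrak D$ has Lebesgue density zero at $(t,x)$, and $\mathfrak d(t')=0$ for some $t'>t$;
\item $(t,x)$ is a Lebesgue point of $v$, $v^2$, $\Cov(\nu)$, $\la\nu,W\ra$, and of $\la\nu,\phi\ra$ for all $\phi\in C_0(\R^d)$;
\item $\la\nu_{t,x},G\ra=\Phi(F,\Sigma)(t,x)$.
\end{itemize}
Fix such a point and suppose that $\nu_{t,x}$ is not a Dirac mass. By Lemma~\ref{lem:e} i) and (W2),
\[
\nu_{t,x}=(1-\theta)\delta_{A_0}+\theta\delta_{A_1},\qquad0<\theta<1,\qquad f:=f(A_0,A_1)\neq0 .
\]
We label the two points so that $f<0$ if $p>2$, and $f>0$ if $p<2$. Put
\[
\hat F=A_1-A_0,\qquad\hat S=S(A_1)-S(A_0),\qquad c=(\hat F\cdot\hat S)^{1/2},\qquad\bar v=v(t,x).
\]
Then $\Cov(\nu_{t,x})=c^2\theta(1-\theta)$ and
\begin{equation}\label{eq:jump}
W(A_1)-W(A_0)-S(A_0)\cdot\hat F=\tfrac12c^2+f .
\end{equation}

Compose all fields with the map $(s,y)\mapsto(t+rs,x+ry)$. For $p>2$ this replaces $\eps_k$ by $\eps_k/r$ in \eqref{eq:a1} and \eqref{eq:c1}. For $p<2$ it replaces $\omega_k$ by $r\omega_k$ in \eqref{eq:c2}. Let first $k\to\infty$ and then $r\to0$, and take a diagonal sequence, for which we keep the same notation. In view of \eqref{eq:D}, locally on $\R^{1+d}$ the sequence $F_k$ generates $\nu_{t,x}$, and
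\begin{equation}\label{eq:v2}
v_k\wto\bar v,\qquad v_k^2\wto\bar v^2+c^2\theta(1-\theta),\qquad W(F_k)\wto\la\nu_{t,x},W\ra
\end{equation}
as measures. Moreover $\eps_k\to0$, and $\kappa_k,\omega_k\to0$ in $L^1_\loc$. If $p<2$, then also $Z_k\to0$ in $L^2_\loc$.

In particular $|F_k|^p$ is locally equi-integrable. Let $\mu_k$ be the indicator function of $\{|F_k-A_1|<|F_k-A_0|\}$. Then $\mu_k\wto\theta$ and, locally,
\begin{equation}\label{eq:mu}
F_k-A_{\mu_k}\to0\text{ in }L^p,\qquad S(F_k)-S(A_{\mu_k})\to0\text{ in }L^{p'},\qquad W(F_k)-W(A_{\mu_k})\to0\text{ in }L^1.
\end{equation}

\emph{Step 2: Replacing the velocity.} From now on we work in the unit ball $B\subset\R^{1+d}$. Define
\[
w_k=\bar v+\Delta_{t,x}^{-1}\partial_t\,(\hat S+\hat F)\cdot\nabla\big(\mathbf 1_B(\mu_k-\theta)\big).
\]
The operator is a Fourier multiplier of order zero. So $w_k$ is locally bounded in $L^q$ for all $q<\infty$, and $w_k\wto\bar v$.

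If $p>2$, let $g^\sharp$ be the spatial convolution of $g$ with an even mollifier of radius $\eps_k$. If $p<2$, let $g^\sharp=g$. We claim that for every polynomial $\pi$ and every $q<\infty$,
\begin{equation}\label{eq:sh}
\pi(w_k,\mu_k)^\sharp-\pi(w_k,\mu_k)\to0\quad\text{in }L^q_\loc .
\end{equation}
Only $p>2$ needs a proof. Interpolation between $F_k$ and $\sqrt{\kappa_k}$ shows that $\eps_k^j\nabla^jF_k\to0$ in $L^2_\loc$ for $1\leq j\leq m-1$. So spatial shifts of length at most $\eps_k$ change $F_k$ by $o(1)$ in $L^2_\loc$, uniformly in the shift. By \eqref{eq:mu} the same is true for $\mu_k$, and hence for $w_k$. The $L^q$ bounds then give \eqref{eq:sh}. We also see that $C_\iota\to0$ in $L^1_\loc$ in \eqref{eq:c1}.

Let $q_0=\min(p,p')$. After convolution, the last term of \eqref{eq:a1} is the divergence of a field tending to zero in $L^2_\loc$. In both cases, \eqref{eq:mu} and \eqref{eq:sh} therefore give
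\[
\partial_tv_k^\sharp=\dv(\mu_k\hat S+o(1)),\qquad\nabla v_k^\sharp=\partial_t(\mu_k\hat F+o(1)),
\]
with errors in $L^{q_0}(B)$. Thus $\Delta_{t,x}(v_k^\sharp-w_k)=\partial_t\dv o(1)$ in $B$. By the Calder\'on--Zygmund estimate, $v_k^\sharp-w_k$ is the sum of a harmonic function and a term tending to zero in $L^{q_0}(B)$. Since it converges weakly to zero, $v_k^\sharp-w_k\to0$ in $L^{q_0}_\loc(B)$. Using also $\curl F_k=0$, we arrive at
\begin{equation}\label{eq:L}
\partial_tw_k\approx\hat S\cdot\nabla\mu_k,\qquad\nabla w_k\approx\hat F\,\partial_t\mu_k,\qquad\hat F_i\,\partial_{x_j}\mu_k\approx\hat F_j\,\partial_{x_i}\mu_k .
\end{equation}

Lemma~\ref{lem:dc}, applied to $(w_k,-\mu_k\hat S)$ and $(w_k,\mu_k\hat F)$, shows that $w_k^2\wto\bar v^2+c^2\theta(1-\theta)$. By \eqref{eq:v2}, this is also the limit of $v_k^2$. For $\zeta\in C_c^\infty(B)$ we have
\[
\int\zeta v_kw_k=\int v_k(\zeta w_k)^\sharp+o(1)=\int\zeta v_k^\sharp w_k+o(1)=\int\zeta w_k^2+o(1).
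\]
Consequently $v_k-w_k\to0$ in $L^2_\loc(B)$.

\emph{Step 3: The additional conservation law.} Let $D=c^{-1}\hat S\cdot\nabla$. We drop the index $k$. From \eqref{eq:L} we get
\begin{equation}\label{eq:L2}
\partial_tw\approx cD\mu,\qquad Dw\approx c\,\partial_t\mu,\qquad c\nabla\mu\approx\hat FD\mu .
\end{equation}
We use \eqref{eq:c1} with $\xi=\hat S$ if $p>2$, and \eqref{eq:c2} if $p<2$. By Step 2 and \eqref{eq:mu}, replacing $(v,F)$ by $(w,A_\mu)$ changes the densities and fluxes by $o(1)$ in $L^1_\loc$. This is where the two cases differ: $vF$ is controlled when $p>2$, and $vS(F)$ when $p<2$. The new densities and fluxes are polynomials in $(w,\mu)$.

Let $p>2$. The convolution of the right hand side of \eqref{eq:c1} is $\approx0$. By \eqref{eq:sh} we obtain
\[
\partial_t\big(w(\hat S\cdot A_0+c^2\mu)\big)\approx\dv\big((\hat S\cdot A_0+c^2\mu)(S(A_0)+\mu\hat S)\big)+cD\big(\tfrac12w^2-W(A_\mu)\big).
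\]
By \eqref{eq:L2}, \eqref{eq:jump} and $\mu^2=\mu$, this reduces to
\begin{equation}\label{eq:r1}
\partial_t(cw\mu)\approx D\big(\tfrac12w^2+\tfrac12c^2\mu^2-f\mu\big).
\end{equation}

Let $p<2$. Then $\omega\approx0$, as one sees by taking a primitive in time. So
\[
\partial_t\big(\tfrac12w^2+W(A_\mu)\big)\approx\dv\big(w(S(A_0)+\mu\hat S)\big).
\]
By \eqref{eq:L} and \eqref{eq:jump}, this reduces to
\begin{equation}\label{eq:r2}
\partial_t\big(\tfrac12w^2+\tfrac12c^2\mu^2+f\mu\big)\approx D(cw\mu).
\end{equation}

\emph{Step 4: Conclusion.} Put $a=\frac12(\mu+w/c)$ and $b=\frac12(\mu-w/c)$, so that
\[
a+b=\mu,\qquad cw\mu=c^2(a^2-b^2),\qquad\tfrac12w^2+\tfrac12c^2\mu^2=c^2(a^2+b^2).
\]
Let $\partial_1=\partial_t+D$. Let $\partial_2=D-\partial_t$ if $p>2$, and $\partial_2=\partial_t-D$ if $p<2$. Let $\partial_3,\dots,\partial_{d+1}$ be the spatial derivatives along a basis of $\hat F^\perp$. Since $\hat S\cdot\hat F\neq0$, these are the partial derivatives in a linear coordinate system.

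The first two conditions in \eqref{eq:two} follow from \eqref{eq:L} and \eqref{eq:L2}. Each of \eqref{eq:r1} and \eqref{eq:r2} is the third condition, with $\gamma=|f|/(2c^2)>0$. Lemma~\ref{lem:two}, applied on a small cube in these coordinates, gives $\theta\in\{0,1\}$. This is a contradiction.
\end{proof}

\section{Existence and non-uniqueness of weak solutions}

We can now state the main results. In the first two, $(u_0,v_0)\in W_0^{1,p}\times L^2$ is arbitrary.

\begin{theorem}\label{th:main}
Suppose that \emph{(W1)}, \emph{(W2)} hold. Then \eqref{eq:w} has a global weak solution with
\begin{equation}\label{eq:cons}
E(t)=E_0\ \text{ for a.e.\ }t\geq0,\qquad E(t)\leq E_0\ \text{ for all }t\geq0 .
\end{equation}
It attains the datum strongly in $W_0^{1,p}\times L^2$. This applies to $W(A)=\frac1p|A|^p$ for every $p\in(1,\infty)\setminus\{2\}$, and to $W(A)=\frac12|A|^2+\frac14|A|^4$ with $p=4$.
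\end{theorem}

\begin{theorem}\label{th:z}
Suppose that \emph{(W1)} holds, and let $z\in C([0,\infty))$ satisfy $z(t)>E_0$ for $t>0$. Then \eqref{eq:w} has infinitely many global weak solutions with $E=z$ a.e.\ and $E\leq z$ everywhere. If $z(0)=E_0$, they attain the datum strongly.
\end{theorem}

\begin{theorem}\label{th:non}
Suppose that \emph{(W1)} holds. The data for which \eqref{eq:w} has infinitely many global weak solutions satisfying \eqref{eq:cons} are dense in $W_0^{1,p}\times L^2$.
\end{theorem}

In Section~\ref{s:ci} we turn strict dissipative solutions into weak solutions. In Section~\ref{s:rep} we find strict solutions on short intervals and insert the resulting weak solutions into a given dissipative solution. The theorems are deduced in Section~\ref{s:app}.

\subsection{Construction by convex integration}\label{s:ci}

Fix a strict dissipative solution $(u_*,\Sigma_*,z)$ on $I=[t_0,t_1]$, with state $U_*$. For $\Psi\in C_c^\infty((t_0,t_1)\times\Omega;\R^d)$, the pair $(\dv\Psi,\partial_t^2\Psi)$ solves \eqref{eq:lin}. Its state is
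\[
\mathcal L\Psi=(\partial_t\dv\Psi,\nabla\dv\Psi,\partial_t^2\Psi).
\]
Given a wave $\hat U$ and a test function $\zeta$, put $\vartheta=\hat vt+\hat F\cdot x$. Then, uniformly as $n\to\infty$,
\begin{equation}\label{eq:pw}
\mathcal L\big(-(n\hat v)^{-2}\zeta\cos(n\vartheta)\hat\Sigma\big)=\zeta\cos(n\vartheta)\,\hat U+O(1/n).
\end{equation}
Let $X_0$ be the set of all $U=U_*+\mathcal L\Psi$ with $\cE(U)<z$ on $I$. By Lemma~\ref{lem:e} iii), it is bounded in $C(I;\X)$.

\begin{lemma}\label{lem:osc}
For every $R\geq1$ there is $\delta>0$ with the following property. Let $U\in X_0$ satisfy
\[
\text{\emph{(a)}}\ \ \big|\{(t,x):U(t,x)\in\mathcal O_R\}\big|>\frac1R\qquad\text{or}\qquad\text{\emph{(b)}}\ \ \int_I(z-\cE(U))\dif t>\frac1R .
\]
Then there are $U_n\in X_0$ with $U_n\wto U$ in $L^2(I;\X)$ and $\|U_n-U\|_{L^1(I\times\Omega)}\geq\delta$.
\end{lemma}

\begin{proof}
Note that $\min_I(z-\cE(U))>0$. All functions below take values in a fixed ball of $\X$. Let $L$ be a Lipschitz constant of $\cE$ on this ball.

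Assume (a) and let $\sigma>0$ be small. Choose a bounded continuous $V$ on $I\times\Omega$ with $\sup_t\|U-V\|_\X\leq\sigma$. For small $\sigma$, the open set $\{V\in\mathcal O_R\}$ still has measure larger than $1/R$. Pick finitely many disjoint cubes $Q_i$ in it, of total measure at least $1/(2R)$, on each of which $V$ differs by at most $\sigma$ from its central value $V_i$. Redefine $V$ as $V_i$ on $Q_i$.

Let $\hat U_i$ be the wave given by Lemma~\ref{lem:e} iv) at $V_i$. Take $\zeta_i\in C_c^\infty(Q_i;[0,1])$ with $\iint\zeta_i\geq|Q_i|/2$, and let $U_n-U$ be the sum of the corresponding fields \eqref{eq:pw}. Since $e$ is affine on the segments, there are constants $\ell_i$ with
\[
\cE\Big(V+\sum_i\zeta_i\cos(n\vartheta_i)\hat U_i\Big)-\cE(V)=\sum_i\ell_i\int_\Omega\zeta_i\cos(n\vartheta_i)\dif x .
\]
The right hand side tends to zero uniformly in $t$, because $\hat F_i\neq0$. So $\cE(U_n)\leq\cE(U)+CL\sigma+o(1)$, and $U_n\in X_0$ for small $\sigma$ and large $n$. Moreover $\lim\|U_n-U\|_{L^1}\geq\delta_R/(2\pi R)$.

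Assume (b). Fix, independently of $U$, a wave $\hat U$ and a nonzero $\zeta_0\in C_c^\infty(\Omega)$ with $\|\zeta_0\hat U\|_\X\leq\min(1,1/(2L))$. Choose $\chi\in C_c^\infty(t_0,t_1)$ with $0\leq\chi\leq z-\cE(U)$ and $\int\chi\geq1/R$. Use \eqref{eq:pw} with $\zeta=\chi\zeta_0$. Then $\cE(U_n)\leq\cE(U)+\chi/2+O(1/n)<z$ for large $n$, and $\lim\|U_n-U\|_{L^1}\geq2|\hat U|\|\zeta_0\|_{L^1}/(\pi R)$.
\end{proof}

\begin{proposition}\label{prop:ci}
There are infinitely many weak solutions on $I$ with $E=z$ a.e., for which $(u,v)$ agrees with $(u_*,v_*)$ at $t_0$ and at $t_1$.
\end{proposition}

\begin{proof}
Let $X$ be the weak closure of $X_0$ in $L^2(I;\X)$. It is a compact metrizable space. Each element of $X$ is the state of a solution $(u,\Sigma)$ of \eqref{eq:lin} and belongs to $L^\infty(I;\X)$. The difference $(u-u_*,\Sigma-\Sigma_*)$, extended by zero, solves \eqref{eq:lin} for $t\in\R$. By weak continuity, the end states are therefore those of $u_*$.

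The identity map from $X$ to $L^2(I;\X)$ with the strong topology is a pointwise limit of continuous maps, namely of mollifications. By Baire's theorem, its points of continuity are dense in $X$. There are infinitely many of them, because $X_0$ is infinite.

Let $U$ be a point of continuity, and let $U^j\in X_0$ converge to $U$ weakly, hence strongly. Then $\cE(U)\leq z$ a.e. Suppose that $\Sigma\neq S(F)$ or $\cE(U)<z$ on a set of positive measure. Then (a) or (b) holds for $U^j$, for some $R$ and all large $j$. Lemma~\ref{lem:osc} and a diagonal argument give $\tilde U^j\in X_0$ with $\tilde U^j\wto U$ and $\|\tilde U^j-U^j\|_{L^1}\geq\delta$. This contradicts continuity at $U$. Hence $\Sigma=S(F)$, and $E=\cE(U)=z$ a.e.\ by Lemma~\ref{lem:e} ii).
\end{proof}

\subsection{Replacement of solutions}\label{s:rep}

Let $(u,\Sigma,z)$ be a dissipative solution on $[0,\infty)$, and put
\[
\mathcal N=\{t>0:\cE(U(t))<z(t)\}.
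\]
This set is only measurable and need not contain an interval.

\begin{lemma}\label{lem:rep}
Let $t_0\in\mathcal N$ be a Lebesgue point of $t\mapsto U(t)\in\X$. For suitable $t_1>t_0$, arbitrarily close to $t_0$, there is a strict dissipative solution $(u_*,\Sigma_*,z)$ on $[t_0,t_1]$ such that $(u_*,v_*)=(u,v)$ at $t_0$ and at $t_1$.
\end{lemma}

\begin{proof}
For $\tau>0$ let $g=\mathbf 1_{(t_0,t_0+\tau)}\|U-U(t_0)\|_\X$. By the weak type inequality, there is a Lebesgue point $t_1\in(t_0,t_0+\tau)$ of $U$ with $\cM g(t_1)\leq C\tau^{-1}\|g\|_{L^1}$. Since $t_0$ is a Lebesgue point,
\begin{equation}\label{eq:max}
\cM g(t_0)+\cM g(t_1)\to0\quad\text{as }\tau\to0 .
\end{equation}

Let $\rho\in C_c^\infty(-1,1)$ be an even probability density. Then $\rho_1(s)=\int_s^1r\rho(r)\dif r$ also has compact support in $(-1,1)$. For $0<\eta<1/2$ put $h(t)=\eta(t-t_0)(t_1-t)/(t_1-t_0)$. For $t\in(t_0,t_1)$ define
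\begin{align*}
u_*(t)&=\int u(t+hs)\,\rho(s)\dif s,\qquad v_*(t)=\int v(t+hs)\,(1+h's)\rho(s)\dif s,\\
\Sigma_*(t)&=\int\Sigma(t+hs)\big((1+h's)^2\rho(s)+hh''\rho_1(s)\big)\dif s .
\end{align*}
These functions solve \eqref{eq:lin}. This follows from the chain rule and the identity
\[
\int v(t+hs)\,s\rho(s)\dif s=h\int\partial_tv(t+hs)\,\rho_1(s)\dif s .
\]

We have $|h'|\leq\eta$ and $|hh''|\leq\eta^2$. Moreover, $h(t)$ lies between $\eta/2$ and $\eta$ times the distance from $t$ to $\{t_0,t_1\}$. As both end points are Lebesgue points, $U_*$ extends continuously to $[t_0,t_1]$, with $(u_*,v_*)=(u,v)$ at $t_0$ and $t_1$. The same bounds give
\[
\sup_{t\in[t_0,t_1]}\|U_*(t)-U(t_0)\|_\X\leq C\eta\|U(t_0)\|_\X+\frac C\eta\big(\cM g(t_0)+\cM g(t_1)\big).
\]
Choose first $\eta$ and then $\tau$ small. By \eqref{eq:max} and the continuity of $\cE$ and $z$, we get $\cE(U_*)<z$ on $[t_0,t_1]$.
\end{proof}

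\begin{proposition}\label{prop:glue}
Suppose that $(u,\Sigma,z)$ satisfies \eqref{eq:rig}. Then there is a global weak solution with the same datum, such that $E=z$ a.e.\ and $E\leq z$ everywhere. If $\mathcal N\cap(T,\infty)$ has positive measure, then there are infinitely many such solutions, all of which coincide on $[0,T]$.
\end{proposition}

\begin{proof}
The intervals from Lemma~\ref{lem:rep} which do not contain $T$ form a Vitali cover of almost all of $\mathcal N$. Choose countably many disjoint ones, $I_j$, which cover almost all of $\mathcal N$. On each $I_j$, Proposition~\ref{prop:ci} gives a weak solution $u^j$ with energy $z$ a.e.\ and with the same end states as $u$.

The pairs $\mathbf 1_{I_j}(u^j-u,\,S(\nabla u^j)-\Sigma)$ therefore solve \eqref{eq:lin} for $t\in\R$. They have disjoint supports and their states are locally uniformly bounded in $\X$. So their sum solves \eqref{eq:lin} as well. It vanishes for $t<0$, so by weak continuity it has zero datum.

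Add this sum to $(u,\Sigma)$. On each $I_j$ the result satisfies $\Sigma=S(F)$ and $E=z$ a.e. At almost every other time it equals the original solution, and $\cE(U)=z$. There the same two identities follow from \eqref{eq:rig} and Lemma~\ref{lem:e} ii). Then \eqref{eq:all} gives $E\leq z$ everywhere.

If $\mathcal N\cap(T,\infty)$ has positive measure, then some $I_j$ lies in $(T,\infty)$. On this interval we have infinitely many choices of $u^j$.
\end{proof}

\subsection{Application to the dissipative solutions}\label{s:app}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Proposition~\ref{prop:glue} to the solution from Theorem~\ref{th:d}. Since $E\leq E_0$ and $E$ is lower semicontinuous, $E(t)\to E_0$ as $t\to0$. By \eqref{eq:strong}, the datum is attained strongly. The examples are covered by Lemma~\ref{lem:ex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:z}]
The pair $(u,\Sigma)$ from Theorem~\ref{th:d} is also a dissipative solution with the larger energy variable $z$. Now $\mathcal N$ has full measure, so \eqref{eq:rig} is void and Proposition~\ref{prop:glue} applies. The last claim follows from \eqref{eq:strong} as before.
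\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:non}]
Fix a datum $(u_0,v_0)$. Apply Proposition~\ref{prop:glue} as in the previous proof, with $z\equiv E_0+1/n$ and $T=1$. We obtain infinitely many weak solutions which agree with one function $u^n$ on $[0,1]$.

Choose $s_n\in(0,1)$ at which the energy of $u^n$ equals $E_0+1/n$. By weak continuity we can take $s_n$ so small that $(u^n,v^n)(s_n)\wto(u_0,v_0)$ as $n\to\infty$. By \eqref{eq:strong}, this convergence is strong. Shifted in time by $s_n$, the solutions above are infinitely many global weak solutions with datum $(u^n,v^n)(s_n)$, and each of them satisfies \eqref{eq:cons} with the energy of this datum.
\end{proof}

\appendix
\section{A div--curl lemma}

The lemma of Murat \cite{Mu78} and Tartar \cite{Ta79} states the following. If $A_k\wto A$ and $B_k\wto B$ in $L^2_\loc$, and $\dv A_k$ and $\curl B_k$ are precompact in $H^{-1}_\loc$, then $A_k\cdot B_k\to A\cdot B$ in the sense of distributions. We have used the following variant, which is also a consequence of \cite{CDM11}.

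\begin{lemma}\label{lem:dc}
Let $A_k\wto A$ and $B_k\wto B$ in $L^3_\loc$ on an open subset of $\R^n$. If $\dv A_k\approx0$ and $\curl B_k\approx0$, then $A_k\cdot B_k\to A\cdot B$ in the sense of distributions.
\end{lemma}

\begin{proof}
Write $\dv A_k=\dv H_k$ with $H_k\to0$ in $L^1_\loc$. Let $\zeta$ be a test function, and regard its support as a subset of a large torus. With $\Lambda=(1-\Delta)^{-1/2}$,
\[
\Lambda\dv(\zeta A_k)=\Lambda\dv(\zeta H_k)+\Lambda\big(\nabla\zeta\cdot(A_k-H_k)\big).
\]
The second term on the right is precompact in $L^1$. The first tends to zero in measure, because $\Lambda\dv$ is of weak type $(1,1)$. The left hand side is bounded in $L^3$, and so it is precompact in $L^2$. Hence $\dv A_k$ is precompact in $H^{-1}_\loc$. The same argument applies to each component of $\curl B_k$, and the classical lemma concludes the proof.
\end{proof}

\end{document}
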